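# Existence of perfect Bayesian equilibria in continuous dynamic games with asymmetric information and public messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study dynamic games, with finite or infinite horizon, in which $N\ge2$ players receive private signals and take both hidden and publicly observed actions, all from compact metric spaces. Such a game may have no perfect Bayesian equilibrium (PBE) even when its data are continuous. Public randomization is known to restore existence when there is no private information, and cheap talk is known to restore it in two-stage signaling games. We prove that every game in the class has an exact PBE once each player can attach a costless public message to each action. Signals may be correlated through a positive continuous density, and no mediator or outside randomization is needed. The proof is a backward-forward recursion on common beliefs, in which each player announces the posterior that its own move should induce. The recursion generates all PBE payoffs and outcomes. Every limit of approximate equilibrium outcomes without messages is an exact equilibrium outcome with messages, and we give conditions for the converse. As an application, we obtain equilibria of multi-round auctions with public bids and endogenous tie-breaking.

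## I. Introduction

Many strategic interactions combine private information with public actions chosen from a continuum. In a sequential auction, bidders with private valuations watch the bids of earlier rounds. In bargaining, a buyer and a seller infer each other's values from the prices offered. In an oligopoly, firms with private costs and hidden investments see each other's prices. The usual solution concept for these models is PBE [2].

Finite games always have a PBE [3]. Games with compact action sets and continuous payoffs need not, for two known reasons. Small differences in early actions can serve to correlate later play, as shown by Harris, Reny and Robson [4]. They can also serve to transmit a type, as shown by van Damme [5] and Manelli [6]. In both cases approximate equilibria rely on differences that disappear in the limit.

Each failure has a remedy in its own setting. A public random signal restores existence in multi-stage games without private information [4]. Cheap talk restores it in games with one informed sender and one receiver [6]. The natural next question is whether such a payoff-irrelevant extension works when several informed players take exactly observed continuous actions over many periods. To our knowledge this has remained open. We answer it affirmatively.

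### A. Contributions

1. Every game of Section II has an exact PBE in Borel behavior strategies, for finite or infinite horizon (Theorem 2). Sequential rationality holds for every type after every history.
2. A recursion on common beliefs generates exactly the PBE payoffs and outcomes (Theorems 1 and 2). On the path, a message need only contain a posterior and a random number.
3. Limits of $\varepsilon$-PBE outcomes without messages are PBE outcomes with messages. The converse holds for action sets without isolated points, under a condition on the signals (Theorem 3).

The method comes from the sequential decomposition of Vasal, Sinha and Anastasopoulos [1] for games with finite actions and types. They index continuation values by a common belief and a private type. In each period they solve a fixed-point problem in which the belief update is held at the equilibrium prescription while a player optimizes. They then build strategies forward in time.

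That fixed-point problem is hard to solve because Bayes' rule and the value functions are discontinuous. We replace the value functions by compact sets, and we treat the posterior as part of a player's move. Bayes' rule then becomes a linear constraint, and the one-period problem is closed under limits.

### B. Relevant Literature

The closest results are [4] and [6]. He and Sun [7] weaken the continuity and public randomization assumptions of [4], still without private information. Simon and Zame [8] and Jackson, Simon, Swinkels and Zame [9] prove existence in one-shot discontinuous games with endogenous sharing rules. The latter paper allows private information and communication.

For multi-stage games with private information, Myerson and Reny [10] prove existence of perfect conditional $\varepsilon$-equilibria for each $\varepsilon>0$. Their limits are finitely additive distributions that need not come from strategies. Khan, Pedersen and Stinchcombe [11] obtain Nash equilibria in finitely additive strategies.

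Greinecker, Meier and Podczeck [12] prove existence of exact sequential equilibria without messages, under an assumption that excludes exact observation of a continuum of actions. That excluded case is our subject. They require less continuity in signals than we do, so neither theorem contains the other.

Decompositions based on common beliefs also appear in [13] for teams and in [14] for games. The preprint [15] addresses solvability of the equation in [1], and we do not use it. By Section III, no existence theorem without an extension can hold under our assumptions.

We borrow several other devices:

- self-generating sets [16], [17];
- limits of joint laws of actions and continuation payoffs [4], [8];
- posteriors as messages [18], [19], and jointly controlled lotteries [18];
- absorbing correlation into a density [20];
- truncation of the horizon [21];
- coding messages into actions [6].

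### C. Notation

Superscripts index players, subscripts index time, and primes mark the next period. For a compact metric space $E$, $\Delta(E)$ is the set of Borel probability measures with the weak topology, and $C(E)$ is the set of continuous functions with the supremum norm. We write $\langle g,p\rangle=\int g\,dp$.

We use the following standard facts, in which $E,F$ are compact metric spaces.

- **(T1)** A continuous surjection $E\to F$ has a Borel right inverse. This follows from the Kuratowski–Ryll-Nardzewski theorem [22].
- **(T2)** For $\kappa\in\Delta(E\times F)$, the conditional law of the second coordinate given the first has a version that is jointly Borel in $\kappa$ and the first coordinate [23, Ch. 7].
- **(T3)** There is a Borel map $\Delta(E)\times[0,1)\to E$ that, for each $\kappa$, carries Lebesgue measure to $\kappa$ [24, Ch. 3].
- **(T4)** Any two uncountable Borel subsets of Polish spaces are Borel isomorphic [23, Ch. 7].
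- **(T5)** A correspondence from a nonempty compact convex subset of a locally convex Hausdorff space to itself has a fixed point if it has closed graph and nonempty convex values [22].

Section II gives the model, and Section III explains the role of messages. Sections IV and V treat the finite and infinite horizons. Section VI compares the games with and without messages, and Section VII treats auctions. Proofs of the lemmas and theorems are in the appendices.

## II. Model and Preliminaries

There are $N\ge2$ players with perfect recall, and periods $t=1,2,\dots$. In period $t$, nature draws a public signal $s^0_t\in S^0_t$ and a private signal $s^i_t\in S^i_t$ for each player $i$. The players then simultaneously choose a public action $a^i_t\in A^i_t$, a hidden action $b^i_t\in B^i_t$ and a public message $m^i_t\in[0,1]$. All these spaces are nonempty compact metric spaces, and $S^0_1$ is a singleton.

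Define the *record* $y_t=(s^0_{1:t},a_{1:t-1})$, the *type* $x^i_t=(s^i_{1:t},b^i_{1:t-1})\in X^i_t$, and $z^i_t=(x^i_t,b^i_t)\in Z^i_t$. The set $Z^i_0$ is a singleton. Given the past, the signals of period $t$ have law

$$
f_t(y_t,x_t)\,P_t(ds^0_t\mid y_{t-1},a_{t-1})\prod_{i=1}^N Q^i_t(ds^i_t\mid y_t,z^i_{t-1}). \tag{1}
$$

Player $i$ maximizes the expectation of $\sum_t R^i_t(y_t,z_t,a_t)$. Rewards are not observed, except through the signals. Messages affect neither rewards nor signals. We assume the following throughout.

- **(A1)** The public action must lie in a nonempty compact set $A^i_t(y_t)\subseteq A^i_t$, which is upper and lower hemicontinuous in $y_t$. The compact set of feasible records is denoted by $Y_t$.
- **(A2)** The kernel $P_t$ is weakly continuous, and $Q^i_t$ is continuous in total variation. The function $f_t$ is continuous and positive, and (1) has mass one.
- **(A3)** Each $R^i_t$ is continuous, and $r_t:=\sum_{n\ge t}\max_i\|R^i_n\|<\infty$.

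The game has *horizon* $T$ if, after period $T$, all signal and action spaces are singletons and all rewards vanish. We call the game $\Gamma$. The same game without messages is the *silent game*.

The model includes discounted games, and games whose payoffs are continuous functions of the whole play. For the latter, write the payoff as a telescoping sum of uniform finite-horizon approximations. It includes the games of [1], and the density $f_t$ allows correlated types and noisy monitoring of hidden actions.

### A. Preliminaries

The *reference law* is obtained by deleting every $f_t$ from (1). Its expectation is written $\mathbb E^0$. Put $\Lambda_t=f_1\cdots f_t$ and $C_t=\|\Lambda_t\|$.

For $y\in Y_t$ and $p\in\mathcal P_t:=\prod_i\Delta(Z^i_{t-1})$, define

$$
\pi^i=p^i\otimes Q^i_t(\cdot\mid y,\cdot)\in\Delta(X^i_t),\qquad
c^i_t(x^i)=\int\Lambda_t(y,x^i,x^{-i})\,\pi^{-i}(dx^{-i}).
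$$

Let $\Gamma_t(y,p)$ be the continuation game that starts in period $t$ at record $y$ with common belief $p$. The original game is the case $t=1$. Public histories in $\Gamma_t(y,p)$ are $h_n=(y_n,m_{t:n-1})$ for $n\ge t$.

An *assessment* consists of strategies and belief updates. A strategy $\beta^i=(\beta^i_n)$ is a sequence of Borel kernels from $(h_n,x^i_n)$ to feasible choices $(b^i_n,a^i_n,m^i_n)$. The updates are Borel maps $\varphi^i_n$ with values in $\Delta(Z^i_n)$, which generate the common beliefs

$$
p_t=p,\qquad p^i_{n+1}=\varphi^i_n(h_n,a^i_n,m^i_n).
$$

We compute $\pi_n$ and $c_n$ from $(y_n,p_n)$ as above. The assessment is *consistent* if, at every $h_n$, the map $\varphi^i_n(h_n,\cdot)$ is a version of the conditional law of $z^i_n$ given $(a^i_n,m^i_n)$ under $\pi^i_n\otimes\beta^i_n(h_n,\cdot)$. Thus Bayes' rule continues to apply after surprises, and the belief about a player does not react to the simultaneous moves of others.

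At $(h_n,x^i)$, player $i$'s belief about $x^{-i}$ is $\Lambda_n\pi_n^{-i}/c^i_n(x^i)$. For a strategy $\sigma$ of player $i$, define the *weighted payoff*

$$
U^i_n(\sigma;h_n,x^i)=\mathbb E^0\Big[\sum_{k\ge n}\Lambda_kR^i_k\Big],
$$

where $x^{-i}_n\sim\pi_n^{-i}$ and the others follow $\beta^{-i}$. Then $U^i_n/c^i_n$ is player $i$'s expected continuation reward in the true game. Since (1) has mass one,

$$
\mathbb E^0[\Lambda_k]=c^i_n(x^i)\quad\text{for all }k\ge n. \tag{2}
$$

Hence $|U^i_n|\le r_nc^i_n$, and the periods after $T$ contribute at most $r_{T+1}c^i_n$ in absolute value.

**Definition 1.** A consistent assessment is an *$\varepsilon$-PBE* if, for all $i,n,h_n,x^i$ and $\sigma$,

$$
U^i_n(\sigma;h_n,x^i)\le U^i_n(\beta^i;h_n,x^i)+\varepsilon\,c^i_n(x^i).
$$

A *PBE* is a $0$-PBE. The same definitions apply to the silent game.

For fixed independent types and finite sets, this is the PBE of [2, Ch. 8]. The next lemma is the usual factorization of common beliefs (compare [1]). Since the true law has density proportional to $\Lambda_n$, it also shows that the beliefs above obey Bayes' rule in the true game.

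**Lemma 1.** *Fix a consistent assessment and a history $h_t$. Draw $x^j_t\sim\pi^j_t$ independently for $j\ne i$, and let these players follow $\beta$. Let player $i$ have any type and any strategy. Under the reference law, for every $n\ge t$:*

1. *Given $(h_n,x^i_n)$, the $x^j_n$, $j\neq i$, are independent with laws $\pi^j_n$.*
2. *Given $(h_{n+1},z^i_n)$, the $z^j_n$, $j\neq i$, are independent with laws $p^j_{n+1}$.*

*If also $x^i_t\sim\pi^i_t$ independently and player $i$ follows $\beta^i$, both statements hold for all $N$ players given the public history alone.*

*Proof.* See Appendix A.

Let $\Omega$ be the compact space of feasible plays $(s_t,a_t,b_t)_{t\ge1}$. The *reference outcome* of an assessment in $\Gamma_t(y,p)$ is the reference law $o\in\Delta(\Omega)$ of the play when $x_t\sim\prod_i\pi^i$. In $\Gamma$, the true law of the play is the *outcome*. Its marginal on $(y_n,x_n)$ has the continuous density $\Lambda_n$ with respect to that of $o$. Therefore convergence of reference outcomes implies convergence of outcomes.

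## III. Motivation for Announced Beliefs

The following game is a version of the example in [5], [6] when $d=1$. Player 1 observes $\theta$, uniform on the unit sphere of $\mathbb R^d$, and chooses $a$ in the unit ball. Player 2 sees $a$ and chooses $\alpha$ in the unit ball. Their rewards are $\theta\cdot\alpha-|a|^2$ and $a\cdot\alpha$.

After $a\ne0$, player 2 must choose $\alpha=a/|a|$. Each type can therefore get arbitrarily close to 1, so in a PBE it must get exactly 1. This forces $a=0$ and $\alpha=\theta$ almost surely. In the silent game this is impossible, even with public randomization. For $d=2$ it is also impossible with countably many messages.

The silent game does have an $\varepsilon$-PBE with $a=\sqrt\varepsilon\,\theta$. As $\varepsilon\to0$ the actions merge, but the posteriors they induce stay apart. The pairs (action, posterior) converge to $(0,\delta_\theta)$. With messages this limit is an equilibrium: player 1 chooses $0$ and announces $\theta$, and player 2 follows the announcement.

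We therefore describe a player's public move by such a pair, which we call a *label*.

## IV. A Methodology for Constructing PBE in Finite Horizon

### A. Backward Recursion

A *state* at time $t$ is a point

$$
e=(y,p,v,o)\in W_t:=Y_t\times\mathcal P_t\times\prod_iC(X^i_t)\times\Delta(\Omega).
$$

Here $v^i(x)$ is the weighted payoff promised to type $x$ of player $i$, and $o$ is the promised reference outcome. We also regard $v^i$ as a function on $Z^i_t$ that ignores the hidden action.

Let $e'=(y',p',v',o')\in W_{t+1}$, with $y'=(y,a,s^0)$. The label of player $i$ in $e'$ is $\ell^i=(a^i,p'^i)$. For $z=(x,b)\in Z^i_t$, put

$$
\gamma^i(e')(z)=\int\Lambda_t(y,x,x^{-i})R^i_t(y,z,z^{-i},a)\,p'^{-i}(dz^{-i})+\int v'^i(z,s)\,Q^i_{t+1}(ds\mid y',z). \tag{3}
$$

The integrals are jointly continuous in $(e',z)$, so $\gamma^i:W_{t+1}\to C(Z^i_t)$ is continuous.

Fix a compact set $E'\subset W_{t+1}$. A measure $\nu\in\Delta(E')$ *starts at* $y$ if, under $\nu$:

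- the record $y'$ extends $y$;
- the $N$ labels are independent;
- given the labels, $s^0$ has law $P_{t+1}(\cdot\mid y,a)$.

Write $u^i_\nu=\int\gamma^i\,d\nu\in C(Z^i_t)$.

Now fix $e\in W_t$ and a measure $\mu$ that starts at $y$. An *option* of player $i$ is a measure $\nu\in\Delta(E')$ that starts at $y$, under which $\ell^i$ is constant and every other label has the same law as under $\mu$. The option is *$\eta$-safe* if $u^i_\nu\le v^i+\eta$ on $Z^i_t$.

**Definition 2.** A measure $\mu\in\Delta(E')$ that starts at $y$ is an *$\eta$-solution at $e$ on $E'$* if the following hold for every $i$.

- **(S1)** The $X^i_t$-marginal of $\mathbb E_\mu[p'^i]$ is $\pi^i$, and $\mathbb E_\mu[o']=o$.
- **(S2)** Almost surely $\mathbb E_\mu[\gamma^i\mid\ell^i]\le v^i+\eta$ on $Z^i_t$. Moreover, $\mathbb E_\mu\langle\gamma^i,p'^i\rangle\ge\langle v^i,\pi^i\rangle-\eta$.
- **(S3)** Every $a^i\in A^i_t(y)$ is within distance $\eta$ of the action of an $\eta$-safe option.
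- **(S4)** For every $x\in X^i_t$ there are an $\eta$-safe option $\nu$ and a hidden action $b$ with $u^i_\nu(x,b)\ge v^i(x)-\eta$.

When $\eta=0$ we say *solution* and *safe*. Let $\Phi_t(E')$ be the set of states that have a solution on $E'$.

Condition (S1) is Bayes' rule and (S2) is optimality on the path. Condition (S3) deters all other actions. Condition (S4) gives a best reply to every type, including types of probability zero. These types matter because a later surprise may give them positive weight.

**Lemma 2.** *Let $E'_n$ be decreasing compact subsets of $W_{t+1}$ with intersection $E'$, and let $\eta_n\to0$. Suppose $\mu_n$ is an $\eta_n$-solution at $e_n$ on $E'_n$. Then $(e_n,\mu_n)$ has a convergent subsequence. For every subsequential limit $(e,\mu)$, the measure $\mu$ is a solution at $e$ on $E'$.*

*Proof.* See Appendix B.

Call a compact set $E\subset W_t$ *admissible* if it projects onto $Y_t\times\mathcal P_t$ and each of its states satisfies

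$$
|v^i|\le r_tc^i_t\ \text{ for all }i,\qquad (y_t,x_t)\text{ has law }\delta_y\otimes\textstyle\prod_i\pi^i\text{ under }o. \tag{4}
$$

**Lemma 3.** *If $E'\subset W_{t+1}$ is admissible, then so is $\Phi_t(E')$.*

*Proof.* See Appendix C.

A sequence of admissible sets $(E_t)_{t\ge1}$ is *self-generating* if $E_t\subseteq\Phi_t(E_{t+1})$ for all $t$. For horizon $T$, such a sequence is obtained as follows.

1. For $t>T$, condition (4) forces $v=0$ and determines $o$ as a continuous function of $(y,p)$. So there is exactly one admissible set, and we take it as $E_t$. By Lemma 3, $E_t=\Phi_t(E_{t+1})$.
2. For $t=T,\dots,1$, set $E_t=\Phi_t(E_{t+1})$.

### B. Forward Recursion

Let $(E_t)$ be self-generating, with any horizon. We construct an assessment in which each public history carries a state $e=(y,p,v,o)\in E_t$. All selections below are jointly Borel in $e$ and their other arguments.

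**Step 1: Selections.** The pairs $(e,\mu)$ with $e\in E_t$ and $\mu$ a solution on $E_{t+1}$ form a compact set, by Lemma 2. By (T1), select a solution $\mu_e$.

The tuples $(e,\mu,a^i,\nu)$ witnessing (S3) also form a compact set, as do the tuples $(e,\mu,x,\nu,b)$ witnessing (S4). By (T1) again, select for each player $i$:

- a safe option $\nu[a^i]$ with action $a^i$, for each feasible $a^i$;
- a safe option $\nu[x]$ and a hidden action $b[x]$ with $u^i_{\nu[x]}(x,b[x])=v^i(x)$, for each type $x$.

**Step 2: Drawing the next state.** There is a Borel map $\psi(\nu,y',p',\xi)\in E_{t+1}$, for $\nu\in\Delta(E_{t+1})$ and $\xi\in[0,1)$, with two properties. Its first two coordinates are always $(y',p')$. If $(y',p')$ is distributed as under $\nu$ and $\xi$ is independent and uniform, then $\psi$ has law $\nu$.

To construct $\psi$, draw $(v',o')$ from its conditional law using (T2) and (T3). Whenever the result lies outside $E_{t+1}$, use a Borel right inverse of the projection $E_{t+1}\to Y_{t+1}\times\mathcal P_{t+1}$ instead.

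**Step 3: Regular labels.** Fix a label $\ell^i$ with a feasible action. Draw the other labels as under $\mu_e$, then $s^0$ from $P_{t+1}$, and then an independent uniform $\xi$. Let $\nu[\ell^i]$ be the resulting law of $\psi(\mu_e,y',p',\xi)$.

This law is an option, and it is a version of the conditional law of $e'$ given $\ell^i$ under $\mu_e$. Call $\ell^i$ *regular* if $\nu[\ell^i]$ is safe. By (S2), $\ell^i$ is regular $\mu_e$-almost surely.

**Step 4: Typical types.** Let $J$ be the law of $(x,b,\ell^i)$ when $\ell^i$ is drawn as under $\mu_e$ and $(x,b)$ is drawn from $p'^i$. By (S1), $x$ has law $\pi^i$. By (S2), the difference $u^i_{\nu[\ell^i]}(x,b)-v^i(x)$ is $J$-almost surely nonpositive and has nonnegative mean. So it vanishes almost surely.

Choose $J(\cdot\mid x)$ by (T2). Call $x$ *typical* if, $J(\cdot\mid x)$-almost surely, the label is regular and this difference vanishes. The typical types form a Borel set of $\pi^i$-measure one.

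**Step 5: Strategies.** By (T4), we may write a message as a pair $(\rho^i,\xi^i)$. The *report* $\rho^i$ lies in the disjoint union of $\Delta(Z^i_t)$ and $X^i_t$, and $\xi^i\in[0,1)$. Every type draws $\xi^i$ uniformly and independently of everything else.

A typical type $x$ draws $(b,a^i,p'^i)$ from $J(\cdot\mid x)$, plays $(b,a^i)$ and reports $p'^i$. Any other type $x$ plays $b[x]$ and the action of $\nu[x]$, and reports $x$.

**Step 6: Updates.** Assign to each public move $(a^i,m^i)$ a safe option with action $a^i$:

- If $\ell^i=(a^i,\rho^i)$ is a regular label, assign $\nu[\ell^i]$ and call the move *regular*.
- If $\rho^i$ is a type and $\nu[\rho^i]$ has action $a^i$, assign $\nu[\rho^i]$.
- Otherwise, assign $\nu[a^i]$.

The new belief $p'^i$ is the belief in the label of the assigned option. The new state is

$$
e'=\psi\Big(\nu,\ y',\ p',\ \textstyle\sum_j\xi^j \bmod 1\Big).
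$$

If exactly one move is irregular, $\nu$ is the option assigned to that move. Otherwise $\nu=\mu_e$.

**Theorem 1.** *Let $(E_t)$ be self-generating, and let $e=(y,p,v,o)\in E_t$. The forward recursion started at $e$ is a PBE of $\Gamma_t(y,p)$. Its initial weighted payoffs are $v$, and its reference outcome is $o$.*

*Proof.* See Appendix D.

Together with the backward recursion, this gives existence in finite horizon.

**Corollary 1.** *If the horizon is finite, every $\Gamma_t(y,p)$ has a PBE.*

### C. Discussion

*Remark 1.* As in [1], a deviating player cannot change the rule by which its moves are interpreted. The proof of Lemma 3 freezes the posteriors and continuations while each type optimizes. Our equilibria are not structured in the sense of [1], since they also depend on promised payoffs and outcomes.

*Remark 2.* The report preserves the information that the actions lose in a limit. The sum of the $\xi^j$ supplies the public randomization of [4], and no single player can bias it.

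*Remark 3.* After a surprise by player $i$, the common belief may be any law on $Z^i_t$. If some $Q^i_t$ lacks full support, this law may charge signals outside its support. We impose no further refinement on such beliefs.

## V. Existence and Characterization for Any Horizon

Let $E^*_t$ be the set of states $(y,p,v,o)$ such that some PBE of $\Gamma_t(y,p)$ has initial weighted payoffs $v$ and reference outcome $o$. Lemma 4 in Appendix E shows that PBE payoffs are continuous in the type, so every PBE defines such a state. Our main result follows.

**Theorem 2.** *Under (A1)–(A3), with finite or infinite horizon, the game $\Gamma$ and every continuation game $\Gamma_t(y,p)$ have a PBE. Moreover, $(E^*_t)$ is self-generating, contains every self-generating sequence, and satisfies*

$$
E^*_t=\Phi_t(E^*_{t+1})\quad\text{for all }t.
$$

*Proof.* See Appendix F.

In particular, the set of PBE outcomes is compact, and the forward recursion reproduces the payoffs and outcome of every PBE.

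The proof first obtains $\varepsilon$-PBE by truncation. It then shows that every $\varepsilon$-PBE decomposes into approximate solutions. By Lemma 2 the limiting states are self-generating, and Theorem 1 turns them into exact equilibria. No limit of strategies is taken.

The proofs of Theorems 1 and 2 never divide by $c^i_t$. If $f_t$ is only nonnegative, they still give a Nash equilibrium that is sequentially rational wherever $c^i_t(x^i)>0$.

## VI. Relation to the Game without Messages

The next result extends to multi-stage games the link between cheap talk and approximate equilibria found in [6].

**Theorem 3.**

*(a) If $\varepsilon_n\to0$, every limit of outcomes of $\varepsilon_n$-PBE of the silent game is the outcome of a PBE of $\Gamma$.*

*(b) Suppose that, in every period up to the horizon, $A^i_t(y)=A^i_t$ for all $y$ and no $A^i_t$ has an isolated point. Suppose also that the signals depend on public actions only through the densities $f_t$, not through $P_t$ or $Q^i_t$. Then every PBE outcome of $\Gamma$ is a limit as in (a).*

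*Proof.* See Appendix G.

Under the conditions of (b), messages add exactly the limits of approximate equilibria. In particular, the silent game then has an $\varepsilon$-PBE for every $\varepsilon>0$.

## VII. A Concrete Example: Multi-Round Auctions

Consider $T$ rounds, with one object sold in each. Bidders submit bids in $[0,1]$, all bids are announced, and a highest bidder wins. Types lie in compact metric spaces and have a positive continuous density with respect to a product measure.

Each bidder's payoff is an arbitrary continuous function of all types, all bids and the list of winners. This allows first-price, second-price and all-pay rules, as well as interdependent values, complementarities and risk aversion. Ties make the game discontinuous in the bids.

**Corollary 2.** *Allow public messages with each round of bids and each announcement of a winner. Then the auction has a PBE under some tie-breaking rule, which may be random and may depend on the public history.*

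*Proof.* Add an auctioneer with no private information, who names the winner in a separate period after each round. The auctioneer's reward is the named bidder's bid minus the highest bid. The enlarged game satisfies (A1)–(A3), so it has a PBE.

The auctioneer's rewards are nonpositive, and it can secure zero from any history. Hence it names a highest bidder at every history. Its strategy is the required rule. ∎

This is a multi-round counterpart of the existence theorem with endogenous tie-breaking in [9].

## VIII. Conclusion

Public messages restore existence of exact PBE in continuous multi-stage games with private signals, hidden actions and exactly observed public actions. A recursion on common beliefs, with posteriors treated as moves, describes all these equilibria.

Two extensions remain open. One is full sequential rationality when the density $f_t$ can vanish. The other concerns continuous actions that some opponents observe exactly and others do not, since the beliefs then no longer factorize.

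## Appendix A: Proof of Lemma 1

Statement 1 holds for $n=t$. Suppose it holds for $n$. Given $(h_n,x^i_n)$, the triples $(z^j_n,a^j_n,m^j_n)$ are independent across players. For $j\neq i$, the triple has law $\pi^j_n\otimes\beta^j_n$.

Conditioning on the public moves and on $b^i_n$ therefore leaves the $z^j_n$, $j\ne i$, independent. By consistency, their laws are $p^j_{n+1}$. Under the reference law, $s^0_{n+1}$ depends only on public variables, so observing it changes nothing. This proves statement 2.

The private signals are then drawn independently from the kernels $Q^j_{n+1}$, which gives statement 1 for $n+1$. The argument for all $N$ players is the same. ∎

## Appendix B: Proof of Lemma 2

**Compactness.** The set $\gamma^i(E'_1)$ is compact in $C(Z^i_t)$. Hence the functions $u^i_\nu$, $\nu\in\Delta(E'_1)$, are uniformly bounded and equicontinuous. By (S4) and the definition of safety, $v^i_n$ is within $\eta_n$ of the function

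$$
x\mapsto\sup\{u^i_\nu(x,b): b\in B^i_t,\ \nu\text{ an }\eta_n\text{-safe option for }(e_n,\mu_n)\}.
$$

These suprema have a common bound and a common modulus of continuity. So $(v^i_n)$ has a uniformly convergent subsequence. The other coordinates of $(e_n,\mu_n)$ lie in compact spaces.

Pass to a subsequence with limit $(e,\mu)$. The measure $\mu$ is carried by each closed set $E'_n$, and hence by $E'$.

**Starting at $y$.** The condition that $\nu$ starts at $y$ is closed in $(y,\nu)$. Weak limits preserve both the extension property and independence. The condition on $s^0$ says that

$$
\mathbb E_\nu[\chi(\ell)g(s^0)]=\mathbb E_\nu\big[\chi(\ell)\langle g,P_{t+1}(\cdot\mid y,a)\rangle\big]
$$

for all continuous $\chi$ and $g$. Both integrands are continuous functions of $e'$.

**Conditions (S1) and (S2).** Condition (S1) and the second part of (S2) pass to the limit by continuity. The first part of (S2) is equivalent to

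$$
\mathbb E_\mu\big[\chi(\ell^i)\big(\gamma^i(e')(z)-v^i(z)-\eta\big)\big]\le0
$$

for all $z$ and all continuous $\chi\ge0$. This also passes to the limit.

**Conditions (S3) and (S4).** Suppose $\nu_n$ is an $\eta_n$-safe option for $(e_n,\mu_n)$ and $\nu_n\to\nu$ along a further subsequence. Then $\nu$ is carried by $E'$ and starts at $y$. Its law of $\ell^i$ is a point mass, and its other label laws agree with those of $\mu$. Since $u^i_{\nu_n}\to u^i_\nu$ uniformly, $\nu$ is a safe option for $(e,\mu)$.

Given $a^i\in A^i_t(y)$, lower hemicontinuity provides feasible actions at the records of $e_n$ that converge to $a^i$. A limit of the corresponding options in (S3) is safe and has action $a^i$. Given $x$, a limit of the pairs $(\nu_n,b_n)$ in (S4) satisfies (S4) with $\eta=0$. ∎

## Appendix C: Proof of Lemma 3

The set $\Phi_t(E')$ is compact by Lemma 2. We show that it projects onto $Y_t\times\mathcal P_t$ and satisfies (4).

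**The projection is onto.** Fix $(y,p)$ and $\eta\in(0,1)$. Choose a finite $\eta$-dense set $\hat A^i\subseteq A^i_t(y)$ for each $i$, and put $\hat A=\prod_i\hat A^i$.

Let $\mathcal T^i$ be the compact convex set of laws on $Z^i_t\times\hat A^i$ with $X^i_t$-marginal $\pi^i$. Fix $\tau^i_0\in\mathcal T^i$ that gives every action in $\hat A^i$ positive probability. For $\tau^i\in\mathcal T^i$, set

$$
\bar\tau^i=(1-\eta)\tau^i+\eta\tau^i_0 .
$$

Let $q^i(a^i)$ be the conditional law of $z^i$ given $a^i$ under $\bar\tau^i$. It is continuous in $\tau^i$, because the probability of $a^i$ is bounded away from zero.

For $a\in\hat A$, let $\mathcal K_a(\tau)$ be the set of measures on $E'$ that start at $y$ and have the constant labels $(a^j,q^j(a^j))$. This correspondence has convex values and closed graph. Its values are nonempty, since a Borel right inverse of $E'\to Y_{t+1}\times\mathcal P_{t+1}$ carries $P_{t+1}(\cdot\mid y,a)$ to such a measure.

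Given $\tau$ and $\kappa=(\kappa_a)_{a\in\hat A}\in\Delta(E')^{\hat A}$, define

$$
\nu^i_{a^i}=\sum_{a^{-i}}\prod_{j\ne i}\bar\tau^j(a^j)\,\kappa_a,\qquad w^i(z,a^i)=u^i_{\nu^i_{a^i}}(z).
$$

Consider the correspondence

$$
(\tau,\kappa)\ \mapsto\ \prod_i\operatorname*{arg\,max}_{\tilde\tau\in\mathcal T^i}\langle w^i,\tilde\tau\rangle\ \times\ \prod_{a\in\hat A}\mathcal K_a(\tau). \tag{5}
$$

The function $w^i$ depends continuously on $(\tau,\kappa)$ and is held fixed in the maximization. So (5) has closed graph and nonempty convex values. By (T5), it has a fixed point.

At this fixed point, put

$$
\mu=\sum_a\prod_j\bar\tau^j(a^j)\,\kappa_a,\qquad v^i(x)=\max_{b,a^i}w^i(x,b,a^i),\qquad o=\mathbb E_\mu[o'].
$$

The measure $\mu$ starts at $y$ and satisfies (S1). Each $\nu^i_{a^i}$ is a safe option, and it is the conditional law of $e'$ given the label $(a^i,q^i(a^i))$. This gives (S3), (S4) and the first part of (S2).

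A Borel choice of maximizers, available by (T1), shows that $\langle w^i,\tau^i\rangle=\langle v^i,\pi^i\rangle$. With $G=\max_i\max_{e'\in E'}\|\gamma^i(e')\|$, it follows that

$$
\mathbb E_\mu\langle\gamma^i,p'^i\rangle=\langle w^i,\bar\tau^i\rangle\ge\langle v^i,\pi^i\rangle-2G\eta .
$$

Thus $\mu$ is a $(1+2G)\eta$-solution at $(y,p,v,o)$. Letting $\eta\to0$, Lemma 2 gives a state of $\Phi_t(E')$ above $(y,p)$.

**Condition (4).** Let $\mu$ be a solution at $e$. Under $o'$, the pair $(y_t,x_t)$ has law $\delta_y$ times the product of the $X^j_t$-marginals of the $p'^j$. Averaging over the independent labels and using (S1) gives the required marginal of $o$.

By (S4), $v^i(x)=u^i_\nu(x,b)$ for some option $\nu$ and some $b$. Put $H=\int\Lambda_t(y,x,x^{-i})\,dp'^{-i}$. The first term of (3) is at most $\|R^i_t\|H$ in absolute value.

In the second term, use $|v'^i|\le r_{t+1}c^i_{t+1}$ and average over $s^0$ given the labels. Since (1) has mass one, the resulting bound is $r_{t+1}H$. Finally, $\mathbb E_\nu[H]=c^i_t(x)$ by independence and (S1). Hence $|v^i(x)|\le r_tc^i_t(x)$. ∎

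## Appendix D: Proof of Theorem 1

By construction, the state $e_n$ is a Borel function of $h_n$, and its first two coordinates are $(y_n,p_n)$.

**Consistency.** Under $\pi^i_n$ the type is almost surely typical. Hence $(z^i,a^i,\rho^i)$ has law $J$, and $\xi^i$ is independent of it. The conditional law of $z^i$ given the public move is therefore the report $\rho^i$. The move is almost surely regular, and in that case the update equals the report. So the assessment is consistent, and Lemma 1 applies.

**The law of the next state.** Fix $h_n$ and any public move of player $i$, and let $\nu$ be the option assigned to it. Let the other players have types drawn from $\pi_n^{-i}$ and follow $\beta^{-i}$.

Their moves are almost surely regular, and their labels are independent with the same laws as under $\mu_{e_n}$. Since $N\ge2$, the sum $\sum_j\xi^j\bmod1$ is uniform and independent of these labels and of $s^0_{n+1}$.

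If player $i$'s move is regular, then $e_{n+1}$ has law $\nu$ by Step 3. If it is irregular, then $(y_{n+1},p_{n+1})$ is distributed as under $\nu$, so $e_{n+1}$ has law $\nu$ by Step 2.

**Sequential rationality.** Let player $i$ have type $x$ and choose the hidden action $b$ together with this move. By Lemma 1 and (3),

$$
\mathbb E^0\big[\Lambda_nR^i_n+v^i_{n+1}(x^i_{n+1})\big]=u^i_\nu(x,b)\le v^i_n(x). \tag{6}
$$

The inequality holds because every assigned option is safe. Under $\beta^i$ it is almost surely an equality. This follows from Step 4 for typical types and from Step 1 for the others.

By Lemma 1, we may iterate (6) from any $(h_n,x)$. For every strategy $\sigma$ and every $T\ge n$,

$$
\mathbb E^0\Big[\sum_{k=n}^{T}\Lambda_kR^i_k+v^i_{T+1}(x^i_{T+1})\Big]\le v^i_n(x),
$$

with equality for $\sigma=\beta^i$. By (4), Lemma 1 and (2),

$$
\mathbb E^0\big|v^i_{T+1}(x^i_{T+1})\big|\le r_{T+1}\mathbb E^0[\Lambda_{T+1}]=r_{T+1}c^i_n(x)\longrightarrow0 .
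$$

Hence $U^i_n(\sigma;h_n,x)\le v^i_n(x)=U^i_n(\beta^i;h_n,x)$.

**The outcome.** Draw all initial types from $\prod_i\pi^i$, and let everyone follow $\beta$. Given $h_n$, the state $e_{n+1}$ has law $\mu_{e_n}$. So (S1) gives $\mathbb E^0[o_n]=o$ for every $n$.

By (4) and Lemma 1, the marginal of $\mathbb E^0[o_n]$ on $(y_n,x_n)$ is the reference law of $(y_n,x_n)$. Since $n$ is arbitrary, $o$ is the reference outcome. ∎

## Appendix E: Intermediate Lemmas for Theorem 2

**Lemma 4.** *For each $i$ and $t$ there is a continuous pseudometric $d^i_t$ on $X^i_t$ with the following property. For every assessment of any continuation game, with or without messages, and every $h_t$, the function $V(x)=\sup_\sigma U^i_t(\sigma;h_t,x)$ satisfies*

$$
|V(x)-V(\tilde x)|\le d^i_t(x,\tilde x).
$$

*Proof.* Define $d^i_t(x,\tilde x)$ as the supremum of $|V(x)-V(\tilde x)|$ over all these functions. It is a bounded pseudometric. It suffices to show that it tends to zero uniformly as the distance between $x$ and $\tilde x$ tends to zero.

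Given $\sigma$, let type $\tilde x$ act as $\sigma$ would if the initial part of its private history were $x$. Fix $T\ge t$, and compare the reference laws of the subsequent signals and moves up to period $T$.

These laws differ only through the kernels $Q^i_n$, evaluated at private histories that differ in their initial part. By uniform continuity, their total variation distance tends to zero uniformly with the distance between $x$ and $\tilde x$. The bounded integrands $\Lambda_nR^i_n$, $n\le T$, are uniformly continuous as well.

By (2), later periods contribute at most $C_tr_{T+1}$ to each payoff. Choosing $T$ large, and then $x$ and $\tilde x$ close, proves the claim. ∎

Let $K^i_t$ be the set of functions $v$ on $X^i_t$ with $\|v\|\le r_tC_t$ and $|v(x)-v(\tilde x)|\le d^i_t(x,\tilde x)$ for all $x,\tilde x$. It is compact by the Arzelà–Ascoli theorem.

Fix a countable dense set $D\subseteq X^i_t$. For an $\varepsilon$-PBE, write $U(x)=U^i_t(\beta^i;h_t,x)$ and define

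$$
v^i(h_t)(x)=\sup_{\tilde x\in D}\big[U(\tilde x)-d^i_t(x,\tilde x)\big]. \tag{7}
$$

This function belongs to $K^i_t$ and is Borel in $h_t$. We have $V-\varepsilon C_t\le U\le V$. By Lemma 4 and the density of $D$, the function in (7) satisfies the same bounds. It is therefore within $\varepsilon C_t$ of $U$.

Let $F^\varepsilon_t$ be the set of states $(y,p,v,o)$ with $v^i\in K^i_t$ for all $i$ and with the following property. The game $\Gamma_t(y,p)$, with or without messages, has an $\varepsilon$-PBE whose reference outcome is $o$ and whose initial weighted payoffs are uniformly within $\varepsilon C_t$ of $v$.

Let $E^\varepsilon_t$ be the closure of $F^\varepsilon_t$. These sets are compact and increase with $\varepsilon$.

**Lemma 5.** *Every $e\in F^\varepsilon_t$ has an $\eta$-solution on $E^\varepsilon_{t+1}$, where $\eta=\varepsilon(2C_t+C_{t+1})$.*

*Proof.* Take an $\varepsilon$-PBE witnessing $e$. After each next history $h'$, its continuation is an $\varepsilon$-PBE of $\Gamma_{t+1}(y',p')$. Its reference outcome and the functions (7) define a Borel map $h'\mapsto e'(h')\in F^\varepsilon_{t+1}$.

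Let $\mu$ be the reference law of $e'(h')$ when the types are drawn from $\prod_i\pi^i$ and everyone follows $\beta$. Each label is a function of that player's own public move. These moves are independent, so $\mu$ starts at $y$. Consistency and Lemma 1 give (S1).

For a feasible public move $k$ of player $i$, let $\nu_k$ be the law of $e'(h')$ when player $i$ makes this move and the others follow $\beta$. It is an option. It is also a version of the conditional law of $e'$ given player $i$'s move.

Let $g(x,b,k)$ be the weighted payoff of type $x$ from playing $(b,k)$ and then returning to $\beta^i$. By Lemma 1 and (3),

$$
|u^i_{\nu_k}(x,b)-g(x,b,k)|\le\varepsilon C_{t+1}. \tag{8}
$$

Write $U(x)$ for the initial weighted payoff under $\beta^i$. Then

$$
g(x,b,k)\le U(x)+\varepsilon C_t\le v^i(x)+2\varepsilon C_t .
$$

So every $\nu_k$ is $\eta$-safe, which gives (S3). Averaging over the moves that have a given label gives the first part of (S2).

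The payoff $U(x)$ is the average of $g(x,b,k)$ under $\beta^i_t(\cdot\mid x)$. Some $(b,k)$ therefore satisfies $g(x,b,k)\ge U(x)$, and (8) gives (S4).

Finally, by consistency, $p'^i$ is the conditional law of $(x,b)$ given $k$. Hence

$$
\mathbb E_\mu\langle\gamma^i,p'^i\rangle=\int u^i_{\nu_k}(x,b)\,d(\pi^i\otimes\beta^i_t)\ge\langle U,\pi^i\rangle-\varepsilon C_{t+1}\ge\langle v^i,\pi^i\rangle-\eta .
$$

This is the second part of (S2). ∎

## Appendix F: Proof of Theorem 2

**Approximate equilibria exist.** Fix $t,y,p$ and $\varepsilon>0$. Choose $T\ge t$ with $2r_{T+1}\le\varepsilon$. By Corollary 1, the game truncated at horizon $T$ has a PBE starting from $(y,p)$.

Extend this PBE beyond $T$ as follows. Each player uses a Borel selection of feasible public actions, a fixed hidden action $b$ and a fixed message. After every move, the update is $\pi^i\otimes\delta_b$.

The extended assessment is consistent. By (2), no deviation gains more than $2r_{T+1}c^i_n$ at any history. It is therefore an $\varepsilon$-PBE. By (7), $E^\varepsilon_t$ projects onto $Y_t\times\mathcal P_t$.

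**The limit sets are self-generating.** Put $\bar E_t=\bigcap_{\varepsilon>0}E^\varepsilon_t$. Each fiber over $(y,p)$ is a nested intersection of nonempty compact sets, so it is nonempty.

States in $E^\varepsilon_t$ satisfy the marginal condition in (4), and also $|v^i|\le r_tc^i_t+\varepsilon C_t$. Thus $\bar E_t$ is admissible.

Given $e\in\bar E_t$, choose $e_n\in F^{1/n}_t$ converging to $e$. Lemmas 5 and 2 give a solution at $e$ on $\bar E_{t+1}$. Hence $(\bar E_t)$ is self-generating. By Theorem 1, every $\Gamma_t(y,p)$ has a PBE.

**Characterization.** Theorem 1 shows that every self-generating sequence is contained in $(E^*_t)$. Conversely, PBE payoffs belong to $K^i_t$ by Lemma 4, so $E^*_t\subseteq F^\varepsilon_t$ for all $\varepsilon>0$. Therefore

$$
E^*_t=\bar E_t. \tag{9}
$$

In particular, $E^*_t\subseteq\Phi_t(E^*_{t+1})$.

For the reverse inclusion, set $E_n=E^*_n$ for $n>t$, and $E_n=\Phi_n(E_{n+1})$ for $n\le t$. By Lemma 3 this sequence is self-generating. So $\Phi_t(E^*_{t+1})=E_t\subseteq E^*_t$. ∎

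## Appendix G: Proof of Theorem 3

**(a)** By (7), the $n$-th approximate equilibrium defines a state in $E^{\varepsilon_n}_1$. A subsequence of these states converges to a state in $\bar E_1$, which equals $E^*_1$ by (9). The reference outcomes converge along this subsequence. The outcomes therefore converge to the outcome of a PBE of $\Gamma$.

**(b)** Fix a PBE of $\Gamma$ and $\varepsilon>0$. Choose $T$ with $4r_{T+1}<\varepsilon$. If the horizon is finite, take $T$ to be the horizon and ignore later periods.

For $\delta>0$, partition each $A^i_t$ into finitely many Borel cells of diameter at most $\delta$, each containing an open ball. The nearest-point cells of a maximal $\delta/2$-separated set have these properties. The cells are uncountable, because $A^i_t$ is compact and has no isolated points.

By (T4), there is a Borel isomorphism $A^i_t\to A^i_t\times[0,1]$ that maps each cell $L$ onto $L\times[0,1]$. Use it to decode each public action of the silent game as an action and a message of $\Gamma$.

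Decoding identifies the histories, strategies and belief updates of the two games. The kernels $P_t$ and $Q^i_t$ do not depend on public actions, so decoding preserves reference laws and consistency. The given PBE thus becomes a consistent assessment of the silent game. Mark its weighted payoffs and normalizers with a tilde.

Decoding moves each action by at most $\delta$. For $n\le T$, it therefore changes $\Lambda_n$ and $\Lambda_nR^i_n$ by at most some $\omega(\delta)$, where $\omega(\delta)\to0$ as $\delta\to0$. By (2), at any history in a period $t\le T$ and for any strategy,

$$
|\tilde U^i_t-U^i_t|\le T\omega(\delta)+r_{T+1}\big(2\tilde c^i_t+\omega(\delta)\big).
$$

The gain from a deviation is at most twice this bound. Since $\tilde c^i_t\ge\min_{n\le T}\min\Lambda_n>0$, the gain is at most $\varepsilon\tilde c^i_t$ when $\delta$ is small. In periods after $T$, any gain is at most $2r_{T+1}\tilde c^i_t$.

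So the assessment is an $\varepsilon$-PBE of the silent game for all small $\delta$. As $\delta\to0$, its reference outcome converges to that of the given PBE, and hence so does its outcome. ∎
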